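\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algpseudocode}
\usepackage{algorithm}
\usepackage{fullpage}
\usepackage{hyperref}

\title{Deterministic Hermitian Diagonalization with Optimal Precision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\magn}[1]{\|#1\|}
\newcommand{\alg}[1]{\textnormal{\texttt{#1}}}
\newcommand{\meps}{\mathbf{u}}
\newcommand{\MM}{\alg{MM}}
\newcommand{\QR}{\alg{QR}}
\newcommand{\M}{\alg{M}}
\newcommand{\fl}{\alg{fl}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\polylog}{polylog}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
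\newtheorem{remark}{Remark}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic floating point algorithm that diagonalizes an $n\times n$ Hermitian matrix to backward error $\eps$ with $\lg(1/\eps)+O(\log n)$ bits of precision and $O(n^{\omega+\eta}+n^2\log\log(1/\eps))$ operations, for any fixed $\eta>0$. The best previous algorithm, due to Shah, is randomized, needs order $\log\log(1/\eps)$ further bits, and does the work of at least order $\log(1/\eps)$ matrix multiplications in its worst-case bound.

One step of refinement then lowers the precision to $\lg(1/\eps)+\frac12\lg n+O(1)$ bits at the same asymptotic cost. This matches Shah's lower bound up to an additive constant. When $\eps$ is below a fixed inverse power of $n$, the algorithm calls matrix multiplication and QR decomposition as black boxes at the working precision. For larger $\eps$ the same bound is reached by simulating $O(\log n)$-bit arithmetic in software.
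\end{abstract}

\section{Introduction}
The input to the problem studied here is an $n\times n$ Hermitian matrix $A$ and a tolerance $\eps\in(0,1/4)$. The output is a matrix $U$ and a real diagonal matrix $D$ with
\begin{equation}\label{goal}
\magn{A-UDU^*}\le\eps\magn A\quad\text{and all singular values of $U$ in }[1-\eps/3,\,1+\eps/3].
\end{equation}
We ask how many floating point operations this takes, and how many bits each operation must carry. For the first quantity the benchmark is the cost of multiplying two matrices, whose exponent is denoted $\omega$. For the second it is $\lg(1/\eps)+O(\log n)$, which is backward stability in the classical sense; see \cite[Section 3.2]{Simons}. Rounding the input already forces $\lg(1/\eps)+\frac12\lg n-O(1)$ bits \cite{Shah}.

Fast eigensolvers are assembled from matrix multiplication and QR decomposition. We suppose that on matrices of order $m$ these cost $O(m^\tau)$ operations and have normwise error $O(m^\nu\meps)$, where $\meps$ is the unit roundoff. By \cite{DDHK,DDH}, one can have $\tau=\omega+\eta$ for any $\eta>0$, with some finite $\nu$. Two families of methods have been built on these routines.

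Spectral bisection: Banks, Garza-Vargas, Kulkarni and Srivastava \cite{BGKS} diagonalize general matrices in near matrix multiplication time with $O(\log^4(n/\eps)\log n)$ bits. Colbrook \cite{Colbrook} recently computed Schur forms with $O(\log(n/\eps))$ bits in near cubic time. For Hermitian matrices the best result we know of is the main theorem of Shah \cite{Shah}, which is our starting point. At constant failure probability it uses
\[
O\big(n^\tau\log(1/\eps)(\log n+\log\log(1/\eps))\big)\text{ operations and }
\lg(1/\eps)+(\nu+4.5)\lg n+2\lg\lg(1/\eps)\text{ bits},
\]
plus lower order terms in the bit count. All three algorithms are randomized.

Reduction to tridiagonal form: Sch\"onhage \cite{Sch} showed that this reduction can exploit fast multiplication. Sobczyk \cite{Sob} proved that it is stable with $O(\log(n/\eps))$ bits, and deduced a deterministic finite precision algorithm for the eigen\textit{values}. For a full diagonalization he obtained $O(n^\tau\log n+n^2\polylog(n/\eps))$ operations in exact arithmetic, by accelerating the divide-and-conquer method of Cuppen \cite{Cuppen} and Gu and Eisenstat \cite{GE94,GE95} with the fast multipole method.

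\subsection{Contributions}
Write $\ell(n)=\lg\lg(4n)$. We present two deterministic algorithms for (\ref{goal}). Both use
\[
O\big(n^\tau\ell(n)+n^2\log\log(1/\eps)\big)
\]
operations, which improves on \cite{Shah} and also on the exact arithmetic count of \cite{Sob}. By Theorem \ref{thm:eig}, the first needs
\[
\lg(1/\eps)+\nu\lg n+\lg\ell(n)+O(1)
\]
bits, for any admissible $\nu>1$. This is only $\lg\ell(n)+O(1)$ more than the bound for a single call to a subroutine. By Theorem \ref{thm:main}, our main result, the second needs
\[
\max\big(\lg(1/\eps)+\tfrac12\lg n,\ (4\nu+3)\lg n\big)+O(1)
\]
bits. This is optimal up to the additive constant whenever $\eps\le n^{-4\nu-5/2}$. Corollary \ref{cor:all} extends the optimal count to all $\eps$, at the price described in Remark \ref{rem:words}. Unlike \cite{Shah}, we do not compute the constants, so we make no claim about bit counts at practical sizes.

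The first algorithm has a classical outline: band reduction followed by divide-and-conquer. In view of \cite{Sob,GE94}, one would expect it to be stable up to some polynomial in $n$. The work lies in losing almost nothing against the subroutines, in either error or time.

Section \ref{sec:band} treats band reduction. We shrink the bandwidth by rapidly growing factors, so that there are $O(\ell(n))$ stages in place of $\lg n$, and we show that each stage has the cost and the error of $O(1)$ matrix products.

Section \ref{sec:update} treats the rank-one update at the heart of divide-and-conquer. We give a short exact argument for the backward error of the Gu--Eisenstat construction. We also give a solver for the secular equation that provably stops after $O(\log\log(1/\meps))$ evaluations in floating point. Section \ref{sec:dc} assembles the first algorithm.

Section \ref{sec:refine} adds a refinement step in the spirit of Ogita and Aishima \cite{OA1,OA2}. We prove, with no assumption on the eigenvalue gaps, that one step brings the error down to that of a single matrix product. The splitting idea of Ozaki, Ogita, Oishi and Rump \cite{OOOR} makes this error $O(\sqrt n\,\meps)$.

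\subsection{Model of computation}
Rounding a real number, and each of the real operations $+,-,\times,/,\sqrt{\cdot}$, incurs an arbitrary relative error of at most $\meps$. The number of bits is $\lg(1/\meps)$, and $\fl(\cdot)$ denotes a computed value. Complex operations then have relative error $O(\meps)$ \cite[Section 3.6]{Higham}. Comparisons, sign changes and scaling by powers of two are exact. Integers of magnitude at most $1/\meps$ are stored exactly, and on numbers of that size $\alg{round}$ returns the nearest integer. As in \cite{Shah}, overflow and underflow are excluded. The algorithms are given $\meps$, which we take to be a power of two; any upper bound on the true unit roundoff will do.

The norm $\magn\cdot$ is the spectral norm. The letters $C$ and $c$ denote sufficiently large and sufficiently small positive constants. They, and the constants in $O(\cdot)$, depend only on the subroutines. No higher order terms are discarded: each $O(\cdot)$ is an inequality that holds under the stated bound on $\meps$.

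We often use that for $m\times m$ matrices
\begin{equation}\label{entrywise}
|\wt x_{ij}-x_{ij}|\le\theta|x_{ij}|\ \text{ for all }i,j\quad\implies\quad\magn{\wt X-X}\le\theta\magn X_F\le\theta\sqrt m\,\magn X.
\end{equation}
The routine $\alg{HERM}(X)$ computes the lower triangle of $(X+X^*)/2$ and mirrors it. Its output is exactly Hermitian, and $\magn{\alg{HERM}(X)-H}\le\magn{X-H}+O(\sqrt m\,\meps)\magn X$ for every Hermitian $H$.

\begin{definition}
A pair $(U,D)$ with $D$ real diagonal is an \textit{$(\alpha,\beta)$-diagonalization} of $A$ if there is a unitary $Q$ with $\magn{U-Q}\le\alpha$ and $\magn{A-QDQ^*}\le\beta$. It has \textit{error} $\delta$ if it is a $(\delta,\delta\magn A)$-diagonalization.
\end{definition}
If the error is $\delta\le1/4$, then $\magn{A-UDU^*}\le\big(\delta+(2\delta+\delta^2)(1+\delta)\big)\magn A\le4\delta\magn A$. So error $\eps/4$ implies (\ref{goal}).

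\begin{remark}[Extended precision]\label{rem:words}
Representing each number by several machine words trades bits for operations. Shah \cite{Shah} sets this device aside because library routines accept only one word per entry. We do the same everywhere except in Corollary \ref{cor:all}. Lemma \ref{lem:split} does write a matrix as a sum of two, but it passes only ordinary floating point matrices to the multiplication routine, at the working precision. Theorems \ref{thm:eig} and \ref{thm:refine} do not use that lemma.
\end{remark}

The following bound is \cite[Proposition 1.1]{Shah}, with the constant adjusted to cover every $n$. It concerns inputs that are rounded on entry, and our upper bounds include this rounding.

\begin{proposition}[Lower bound]\label{prop:lower}
Suppose the input is rounded to the nearest binary floating point numbers with $\lg(1/\meps)$-bit significands. An algorithm that achieves (\ref{goal}) with probability above $1/2$ on every input needs $\lg(1/\meps)\ge\lg(1/\eps)+\frac12\lg n-4$.
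\end{proposition}
\begin{proof}
Let $m\in(n/2,n]$ be a power of two. Let $H$ be a symmetric Hadamard matrix and $J$ the all-ones matrix, both of order $m$. The inputs $A_\pm=(H\pm\meps J/4)\oplus0$ are stored identically, so some output is valid for both. Hence
\[
\meps m/2=\magn{A_+-A_-}\le\eps(\magn{A_+}+\magn{A_-})\le2\eps\sqrt m+\meps m/4,
\]
and $\meps\le8\eps/\sqrt m\le16\eps/\sqrt n$.
\end{proof}

\subsection{Subroutines}
Fix $\tau>2$ and $\nu>1$. We use two deterministic black boxes. Each takes $O(m^\tau)$ operations on $m\times m$ inputs, and we need their guarantees only when $m^\nu\meps\le c$.
\begin{definition}[From \cite{DDHK}]
$\MM$ satisfies $\magn{\MM(X,Y)-XY}=O(m^\nu\meps)\magn X\magn Y$.
\end{definition}
\begin{definition}[From \cite{DDH}]
$[\wt Q,R]=\QR(Y)$ has $r_{ij}=0$ for $i>j$, and for some unitary $Q$,
\[
\magn{\wt Q-Q}=O(m^\nu\meps),\qquad\magn{Q^*Y-R}=O(m^\nu\meps)\magn Y.
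\]
\end{definition}
Both guarantees extend to rectangular matrices with sides at most $m$. For $\MM$, pad with zeros. For $\QR$ of a tall matrix, append zero columns. For $\QR$ of a wide matrix, factor the leading square block and obtain the other columns of $R$ by multiplying with $\wt Q^*$.

\section{Reduction to tridiagonal form}\label{sec:band}
\subsection{The cost of halving the bandwidth}
A Hermitian matrix has \textit{bandwidth} $b$ if $a_{ij}=0$ for $i-j>b$. The reduction in \cite{Sch,Sob} halves the bandwidth $\lg n$ times. The work on the band decays geometrically, but every stage produces a dense unitary matrix, and accumulating these gives the $n^\tau\log n$ in the runtime. We spend the slack in the first cost to lower the second: the narrower the band, the larger the factor by which we shrink it.

Let $N$ be the least power of two with $N\ge n$, and let $\gamma=\min(\tau-2,\nu-1)$. A \textit{stage} takes the bandwidth from $b$ to $b'$, where $b'<b\le N$ are powers of two with $b/b'\le2(N/b)^\gamma$. This condition gives
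\begin{equation}\label{budget}
\frac N{b'}\cdot b^\nu\le2N^\nu\qquad\text{and}\qquad\frac N{b'}\cdot\frac Nb\cdot b^\tau\le2N^\tau.
\end{equation}
A stage consists of $N/b'$ sweeps, which are a block form of the usual bulge chasing \cite{BLS}. Write $(x,y]$ for the set of indices $i\in\{1,\dots,n\}$ with $x<i\le y$. For $1\le s\le N/b'$ put
\[
I_{s,0}=\big((s-1)b',\,sb'\big],\qquad I_{s,k}=\big(sb'+(k-1)b,\ sb'+kb\big]\quad(1\le k\le N/b).
\]
Call a matrix of bandwidth $b$ \textit{$s$-reduced} if $a_{ij}=0$ whenever $j\le sb'$ and $i-j>b'$. Every matrix of bandwidth $b$ is $0$-reduced, and an $(N/b')$-reduced matrix has bandwidth $b'$. Below, $A_{k,l}$ is the block with rows $I_{s,k}$ and columns $I_{s,l}$.

\begin{algorithm}[H]
\caption{$\alg{SWEEP}(A,b,b',s)$}
\begin{algorithmic}[1]
\Require $A$ is Hermitian and $(s-1)$-reduced.
\Ensure $A$ is overwritten by an $s$-reduced Hermitian matrix.
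\State $\wt Q_{s,0}\gets I$
\For{$k=1,\dots,N/b$ with $I_{s,k}\ne\emptyset$}
\State $[\wt Q_{s,k},R]\gets\QR\big(\MM(A_{k,k-1},\wt Q_{s,k-1})\big)$
\State $A_{k,k-1}\gets R$,\quad $A_{k-1,k}\gets R^*$
\State $A_{k,k}\gets\alg{HERM}\big(\MM(\wt Q_{s,k}^*,\MM(A_{k,k},\wt Q_{s,k}))\big)$
\EndFor
\end{algorithmic}
\end{algorithm}

Let $Q_{s,k}$ be the unitary matrix near $\wt Q_{s,k}$ that $\QR$ guarantees, and let $Q_{s,0}=I$. Let $G_{s,k}$ be the $n\times n$ matrix that acts as $Q_{s,k}$ on $I_{s,k}$ and as the identity elsewhere, and define $\wt G_{s,k}$ likewise. Put $Z_s=\prod_{k\ge1}G_{s,k}$, a block diagonal unitary matrix.

\begin{lemma}[One sweep]\label{lem:sweep}
Let $b^\nu\meps\le c$. The output $A'$ of \alg{SWEEP} is $s$-reduced, and $\magn{A'-Z_s^*AZ_s}=O(b^\nu\meps)\magn A$. The sweep takes $O((N/b)b^\tau)$ operations.
\end{lemma}
\begin{proof}
For $k\ge1$, the rows $I_{s,k}$ of $A$ vanish outside the block columns $k-1,k,k+1$. This follows from the bandwidth, together with $(s-1)$-reducedness when $k=1$. So $Z_s^*AZ_s$ differs from $A$ only in the blocks that are overwritten. There it equals $Q_{s,k}^*A_{k,l}Q_{s,l}$, and the guarantees for $\MM$, $\QR$ and $\alg{HERM}$ put the computed block within $O(b^\nu\meps)\magn A$ of this. The error is block tridiagonal, so its norm is at most three times the largest norm of a block.

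The first index of $I_{s,k}$ exceeds that of $I_{s,k-1}$ by $b'$ if $k=1$ and by $b$ otherwise. Since $R$ vanishes below its diagonal, $A'$ is $s$-reduced. There are at most $N/b$ iterations, each of cost $O(b^\tau)$.
\end{proof}

\subsection{Accumulating the transformations}
We must now form $Z_1Z_2\cdots Z_{N/b'}$. Applying the small factors to a dense matrix one at a time can take cubic time, so we group them into tiles. Two-stage eigensolvers use such groupings for data locality \cite{ELPA}; here they are applied recursively.

Call a rectangular array $(G_{p,q})$ of $n\times n$ matrices \textit{staggered} if each $G_{p,q}$ is the identity outside a principal block $J_{p,q}$, and $J_{p,q}\cap J_{p',q'}=\emptyset$ whenever $p<p'$ and $q<q'$. Order the indices by $(p,q)\preceq(p',q')$ if $p\le p'$ and $q\ge q'$. Incomparable factors have disjoint blocks, so they commute. Any two linear extensions of a finite partial order are connected by swaps of adjacent incomparable elements. Hence the left-to-right product along a linear extension does not depend on the extension. We denote it by $\Pi(G)$.

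\begin{lemma}\label{lem:stagger}
Let $G$ be a staggered array.
\begin{enumerate}
\item[(a)] If horizontal and vertical cuts divide $G$ into subarrays, then $\Pi(G)$ is the product of the $\Pi$'s of the subarrays, taken along any linear extension of $\preceq$ on the grid of subarrays.
\item[(b)] Let $G$ and $G'$ be $h\times h$ staggered arrays with the same blocks. If all their members have norm at most $1+a$, where $a\ge0$, and $\magn{G_{p,q}-G'_{p,q}}\le\theta$ for all $p,q$, then $\magn{\Pi(G)-\Pi(G')}\le2h\theta\exp(2ha)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), concatenating linear extensions of the subarrays in this order gives a linear extension of the whole array. For (b), list the indices by increasing $p-q$. This is a linear extension with $2h-1$ layers, on each of which $p-q$ is constant. The blocks in one layer are disjoint. So the products of $G$ and $G'$ over a layer have norm at most $1+a$ and differ by at most $\theta$. Now telescope over the layers.
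\end{proof}

The array $(G_{s,k})_{s,k\ge1}$ is staggered, because $sb'+kb\le s'b'+(k'-1)b$ when $s<s'$ and $k<k'$. Its product is $Z_1\cdots Z_{N/b'}$. For $w\in\{b,2b,4b,\dots,N\}$ and $0\le p,q<N/w$, the \textit{tile} $(p,q)$ of \textit{width} $w$ is the subarray
\[
\big\{(s,k):\ pw<sb'\le(p+1)w,\quad qw<kb\le(q+1)w\big\}.
\]
Its factors act inside $((p+q)w,(p+q+2)w]$. With these intervals as blocks, the products of the tiles of width $w$ again form a staggered array.

The routine \alg{ACCUMULATE} computes the product of every tile, storing only the block of order at most $2w$. A tile of width $b$ has $b/b'$ factors $\wt G_{s,k}$, which are multiplied one after another with $\MM$. A tile of width $2w$ consists of four tiles of width $w$, and by Lemma \ref{lem:stagger}(a) its product takes three calls to $\MM$. The output is the computed product of the single tile of width $N$.

\begin{lemma}[One accumulation]\label{lem:acc}
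Let $\delta=N^\nu\meps\le c$. Then \alg{ACCUMULATE} takes $O(N^\tau)$ operations, and its output is within $O(\delta)$ of $Z_1\cdots Z_{N/b'}$.
\end{lemma}
\begin{proof}
The tiles of width $b$ cost $O(N^\tau)$ in total by (\ref{budget}). Those of width $w>b$ cost $O((N/w)^2w^\tau)$, and these terms sum to $O(N^\tau)$ because $\tau>2$.

There are two kinds of local error. The computed product of a tile of width $b$ is within $O((b/b')b^\nu\meps)$ of the exact one, which is at most $C(b/N)\delta$ by (\ref{budget}). Multiplying four computed tiles of width $v$, each of norm at most $2$, commits an error of at most $Cv^\nu\meps=C(v/N)^\nu\delta$. Fix this $C$ and put $C_1=4C+2C/(2^{\nu-1}-1)$. We show by induction on $w$ that the computed product of a tile of width $w$ is within $C_1(w/N)\delta$ of its exact unitary product $P$.

For $v=b,2b,\dots,w$, let $P_v$ be the exact product of the \textit{computed} tiles of width $v$ inside the given tile. Thus $P_w$ is the matrix we must estimate. Lemma \ref{lem:stagger}(b) with $h=w/b$ and $a=\theta=C(b/N)\delta$ gives
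\[
\magn{P_b-P}\le2C(w/N)\delta\exp(2C\delta)\le4C(w/N)\delta.
\]
Now let $v<w$. By Lemma \ref{lem:stagger}(a), $P_v$ arises from $P_{2v}$ on replacing each computed tile of width $2v$ by the exact product of its four computed subtiles. By induction that product has norm at most $(1+C_1(v/N)\delta)^4\le1+5C_1(v/N)\delta$. Apply Lemma \ref{lem:stagger}(b) with $h=w/(2v)$, $\theta=C(v/N)^\nu\delta$ and $a=(5C_1+C)(v/N)\delta$. For small $c$ we have $\exp(2ha)\le2$, so
\[
\magn{P_{2v}-P_v}\le2C(w/N)(v/N)^{\nu-1}\delta.
\]
Summing over $v\le N/2$ completes the induction.
\end{proof}

\begin{algorithm}[H]
\caption{$[\wt P,T]=\alg{TRIDIAG}(A)$}
\begin{algorithmic}[1]
\State $T\gets A$,\quad $\wt P\gets I$,\quad $j\gets0$
\While{$j<\lg N$}
\State $j'\gets\min(\lg N,\lfloor(1+\gamma)j\rfloor+1)$,\quad $b\gets2^{-j}N$,\quad $b'\gets2^{-j'}N$
\State Run $\alg{SWEEP}(T,b,b',s)$ for $s=1,\dots,N/b'$
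\State $\wt P\gets\MM\big(\wt P,\alg{ACCUMULATE}((\wt G_{s,k}))\big)$,\quad $j\gets j'$
\EndWhile
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Main guarantee for \alg{TRIDIAG}]\label{thm:trid}
Let $A$ be Hermitian with floating point entries and let $n^\nu\ell(n)\meps\le c$. Then $T$ is Hermitian tridiagonal, and there is a unitary $P$ with
\[
\magn{\wt P-P}=O(n^\nu\ell(n)\meps),\qquad\magn{A-PTP^*}=O(n^\nu\ell(n)\meps)\magn A.
\]
The algorithm takes $O(n^\tau\ell(n))$ operations.
\end{theorem}
\begin{proof}
We have $b/b'=2^{j'-j}\le2^{1+\gamma j}=2(N/b)^\gamma$, so every iteration is a stage. After the first stage $j=1$, and every later stage but the last multiplies $j$ by at least $1+\gamma$. So there are $O(\ell(n))$ stages, and the last has $b'=1$.

By Lemmas \ref{lem:sweep} and \ref{lem:acc} and (\ref{budget}), a stage costs $O(n^\tau)$, and the relative errors of its sweeps sum to $O(n^\nu\meps)$. Over all stages they sum to $O(n^\nu\ell(n)\meps)\le1/2$, so $\magn T\le2\magn A$ throughout. Let $P$ be the product of all the $Z_s$ of all stages. Unitary conjugation preserves the norms of earlier errors, which gives the second bound. By Lemma \ref{lem:acc}, each stage adds $O(n^\nu\meps)$ to the error in $\wt P$, which gives the first.
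\end{proof}

\section{Analysis of the rank-one update}\label{sec:update}
This section diagonalizes $D+zz^T$, where $D=\diag(d_1,\dots,d_m)$, $d_1<\dots<d_m$, and all $z_i>0$. Set $d_{m+1}=\infty$ and
\[
f(x)=1+\sum_i\frac{z_i^2}{d_i-x},\qquad S(x)=1+\sum_i\frac{z_i^2}{|d_i-x|}.
\]
On each interval $(d_j,d_{j+1})$ the secular function $f$ is increasing and has exactly one root. These roots are the eigenvalues. Eigenvectors formed directly from approximate roots need not be close to orthogonal. The remedy of Gu and Eisenstat \cite{GE94} is to replace $z$ by the vector $\wh z$ for which the approximate roots are exact.

The construction and the form of the stopping criterion in the next lemma are theirs. They bound $\wh z-z$ one entry at a time. We expand a related vector in the new eigenbasis, which loses only a factor $\sqrt m$ and needs no lower bound on the $z_i$.

\begin{lemma}[Backward error]\label{lem:lowner}
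Suppose that $d_j<x_j<d_{j+1}$ and $|f(x_j)|\le\theta S(x_j)$ for all $j$, where $6\sqrt m\,\theta\le1$. Define
\begin{equation}\label{lowner}
\wh z_i=\left(\frac{\prod_j(x_j-d_i)}{\prod_{j\ne i}(d_j-d_i)}\right)^{1/2},\qquad
y_j=\left(\frac{\wh z_i}{d_i-x_j}\right)_{i=1}^m,\qquad v_j=\frac{y_j}{\magn{y_j}}.
\end{equation}
Then $V=[v_1\ \cdots\ v_m]$ is orthogonal, $D+\wh z\,\wh z^T=V\diag(x_j)V^T$, and $\magn{\wh z-z}\le4\sqrt m\,\theta\magn z$.
\end{lemma}
\begin{proof}
The quantity under the square root is positive by interlacing. Partial fractions give
\[
\frac{\prod_j(x_j-x)}{\prod_i(d_i-x)}=1+\sum_i\frac{\wh z_i^2}{d_i-x}.
\]
Setting $x=x_j$ shows $\wh z^Ty_j=-1$. Also $(D-x_jI)y_j=\wh z$, so $(D+\wh z\,\wh z^T)y_j=x_jy_j$. The $x_j$ are distinct, so $V$ is orthogonal.

Define $r$ by $r_i=(z_i^2-\wh z_i^2)/\wh z_i$. Since $z_i$ and $\wh z_i$ are positive, $|r_i|\ge|z_i-\wh z_i|$. In particular $\magn{\wh z}\le\magn z+\magn r$. From $z_i^2=\wh z_i(\wh z_i+r_i)$ and $\wh z^Ty_j=-1$ we get
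\[
f(x_j)=1+(\wh z+r)^Ty_j=r^Ty_j.
\]
The same two identities and Cauchy--Schwarz give
\[
S(x_j)\le\magn{\wh z}\magn{y_j}+\magn{\wh z+r}\magn{y_j}\le(2\magn z+3\magn r)\magn{y_j}.
\]
Hence $|r^Tv_j|\le\theta(2\magn z+3\magn r)$ for every $j$. The $v_j$ form an orthonormal basis, so $\magn r\le\sqrt m\,\theta(2\magn z+3\magn r)$. Rearranging gives $\magn r\le4\sqrt m\,\theta\magn z$.
\end{proof}

Next we find such points $x_j$. Bisection on a logarithmic scale followed by Newton's method is a known way to obtain a doubly logarithmic iteration count in exact arithmetic \cite{Ye}. In floating point the root may be so ill-conditioned that the Newton step is dominated by noise. We show that the stopping criterion is met before this happens. Assume that the $d_i$ and $z_i$ are floating point numbers with
\begin{equation}\label{regular}
|d_i|\le8,\qquad d_{i+1}-d_i\ge\meps,\qquad z_i\ge\meps,\qquad\magn z\le3.
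\end{equation}

\begin{lemma}[Root finding]\label{lem:root}
Assume (\ref{regular}) and $m\meps\le c$. For each $j$ one can find, in $O(m\log\log(1/\meps))$ operations, an index $k$, a sign $\sigma$ and a floating point number $t>0$ such that the real number $x_j=d_k+\sigma t$ satisfies
\[
d_j<x_j<d_{j+1},\qquad|f(x_j)|=O(\meps\lg(2m))\,S(x_j).
\]
Each difference $d_i-x_j$ can then be computed in two operations with relative error $O(\meps)$.
\end{lemma}
\begin{proof}
\textit{Evaluation.} Let $\Delta=d_{j+1}-d_j$. We only visit points $x=d_k+\sigma t$ with $0<t\le\frac34\Delta$, where $(k,\sigma)$ is $(j,1)$ or $(j+1,-1)$. At such a point $|d_i-x|\ge t/3$ for all $i$. Hence $|d_i-d_k|\le4|d_i-x|$, and evaluating $(d_i-d_k)-\sigma t$ gives $d_i-x$ with relative error $O(\meps)$.

Put $F(t)=\sigma f(d_k+\sigma t)$, and regard $S$ as a function of $t$ too. Then $F'=\sum_iz_i^2/(d_i-x)^2>0$, and
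\begin{equation}\label{derivs}
|F|\le S,\qquad tF'\le3S,\qquad t|F''|\le6F'.
\end{equation}
We sum along a balanced binary tree \cite[Section 4.2]{Higham}. In $O(m)$ operations this yields $F$ with absolute error at most $\xi S$, and $S$ and $F'$ with relative error at most $\xi$, where $\xi$ is a power of two with $\meps\le\xi=O(\meps\lg(2m))$.

We \textit{accept} a point, and stop, if $|\fl(F)|\le\kappa\xi\,\fl(S)$. Here $\kappa\ge4$ is a constant power of two chosen below. An accepted point has $|F|\le3\kappa\xi S$, as required. At a rejected point $|F|\ge\kappa\xi S/2$, so the computed sign of $F$ is correct. It remains to bound the number of rejections.

\textit{Bracketing.} If $j=m$, take $(k,\sigma)=(m,1)$. The root $t_*$ of $F$ is then at most $\magn z^2\le9$. If $j<m$, test $d_j+h$, where $h=\fl(\Delta)/2$. Take $(k,\sigma)=(j,1)$ if $f$ is positive there and $(j+1,-1)$ otherwise. Then $t_*\le0.51\Delta$.

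In the equation $f=0$, the term of index $k$ has magnitude $z_k^2/t_*$. Only the constant $1$ and the poles on the opposite side of the root can cancel it. Those poles are at distance at least $0.49\Delta$, so
\[
\meps^2/t_*\le1+9/(0.49\Delta)\le20/\meps.
\]
Thus $t_*\ge\meps^4$. Start from the bracket $[\meps^4,\fl(5h/4)]$, or $[\meps^4,16]$ if $j=m$. Repeatedly test the computed geometric mean of the endpoints and keep the part containing $t_*$. Each step halves the logarithm of the ratio of the endpoints, up to an additive $O(\meps)$. After $O(\log\log(1/\meps))$ steps we have a point in the window $|t-t_*|\le10^{-3}t_*$.

\textit{Newton's method.} From this point we iterate $t_+=\fl(t-F(t)/F'(t))$, testing every iterate. In the window, each $|d_i-x|$ is within a factor $1\pm0.003$ of its value at $t_*$. So $F'$ and $S$ are within one percent of their values $F'_*$ and $S_*$ at $t_*$. Put
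\[
e=\frac{|t-t_*|}{t_*},\qquad e_+=\frac{|t_+-t_*|}{t_*},\qquad\rho=\frac{\xi S_*}{t_*F'_*}\ge\frac\xi3.
\]
By Taylor's theorem and (\ref{derivs}), an exact Newton step would give $e_+\le4e^2$. Rounding changes the result by $O(\xi S_*/F'_*+\meps t_*)=O(\rho t_*)$. So for an absolute constant $C_0\ge1$,
\[
e_+\le4e^2+C_0\rho.
\]
At a rejected point of the window we have $1.01F'_*t_*e\ge|F|\ge0.99\kappa\xi S_*/2$, so $e\ge\kappa\rho/3$. Choose $\kappa\ge12C_0$. Then every rejected iterate has $e\ge4C_0\rho\ge\meps$. It follows that $e_+\le4e^2+e/4\le e$, so the next iterate stays in the window. If that iterate is also rejected, then $C_0\rho\le e_+/4$, which gives $e_+\le6e^2$. Thus the errors of the rejected iterates decrease quadratically from $10^{-3}$ and remain at least $\meps$. There are $O(\log\log(1/\meps))$ of them.
\end{proof}

We enforce (\ref{regular}) by a small perturbation, so no deflation step is needed.

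\begin{algorithm}[H]
\caption{$\alg{UPDATE}(\Lambda,\zeta)$}
\begin{algorithmic}[1]
\Require Real diagonal $\Lambda$ with $\magn\Lambda\le7$, and $\zeta\in\C^m$ with $\magn\zeta\le2$.
\State Permute the coordinates so that $\lambda_1\le\dots\le\lambda_m$
\State $d_i\gets\lambda_i+32i\meps$,\quad $z_i\gets\max(|\zeta_i|,\meps)$,\quad $\phi_i\gets\zeta_i/|\zeta_i|$ (or $1$ if $\zeta_i=0$)
\State Find $x_1,\dots,x_m$ and all the differences $d_i-x_j$ by Lemma \ref{lem:root}
\State Evaluate (\ref{lowner}) from these differences to get $\wt V$
\State \Return $\diag(\phi_i)\wt V$, with its rows permuted back, and $\diag(\fl(x_j))$
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Main guarantee for \alg{UPDATE}]\label{thm:update}
If $m\meps\le c$, then \alg{UPDATE} returns an $(O(m\meps),O(m\meps))$-diagonalization of $\Lambda+\zeta\zeta^*$ in $O(m^2\log\log(1/\meps))$ operations.
\end{theorem}
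\begin{proof}
Each $d_i$ has rounding error at most $8\meps$, so (\ref{regular}) holds. Let $\Phi$ be the diagonal unitary matrix of the exact phases. Then $\Lambda+\zeta\zeta^*$ is within $O(m\meps)$ of $\Phi(D+zz^T)\Phi^*$.

Lemma \ref{lem:lowner} applies with $\theta=O(\meps\lg(2m))$, because $\sqrt m\lg(2m)=O(m)$. It gives $\magn{\wh z-z}=O(m\meps)$. So $\Lambda+\zeta\zeta^*$ is within $O(m\meps)$ of $(\Phi V)\diag(x_j)(\Phi V)^*$. In particular $|x_j|=O(1)$, and rounding the $x_j$ adds $O(\meps)$.

Each $\wh z_i$ is computed once, from $2m-1$ factors of relative error $O(\meps)$, so it has relative error $O(m\meps)$. The same then holds for each $\magn{y_j}$. Therefore the $(i,j)$ entry of the output is
\[
(1+a_i)\,(\Phi V)_{ij}\,(1+b_j)\,(1+c_{ij}),\qquad a_i,b_j=O(m\meps),\quad c_{ij}=O(\meps).
\]
The $a_i$ and $b_j$ act as diagonal scalings and contribute $O(m\meps)$ to the norm of the error. The $c_{ij}$ contribute $O(\sqrt m\,\meps)$ by (\ref{entrywise}). Apart from root finding, the work is $O(m^2)$.
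\end{proof}

\section{Divide-and-conquer}\label{sec:dc}
We now run Cuppen's recursion \cite{Cuppen}, multiplying the eigenvector matrices with $\MM$. Since $\nu>1$, the errors of the smaller subproblems form a geometric series, and the depth of the recursion does not appear in the bound.

\begin{lemma}[Tridiagonal matrices]\label{lem:dc}
Let $T$ be Hermitian tridiagonal with floating point entries, and let $n^\nu\meps\le c$. A diagonalization of $T$ with error $O(n^\nu\meps)$ can be computed in $O(n^\tau+n^2\log\log(1/\meps))$ operations.
\end{lemma}
\begin{proof}
The case $T=0$ is trivial. Otherwise divide $T$ by the largest modulus of an entry, and multiply the eigenvalues by the same number at the end. For tridiagonal and diagonal matrices this has normwise relative error $O(\meps)$. So we may assume that the largest modulus is $1+O(\meps)$, and it suffices to bound absolute errors.

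Let $b_i=t_{i+1,i}$ and $b_0=b_n=0$. Put $w_i=|b_i|^{1/2}e_i+b_i|b_i|^{-1/2}e_{i+1}$, or $w_i=0$ if $b_i=0$, and put $a_i=t_{ii}-|b_{i-1}|-|b_i|$. Then
\[
T=\diag(a_i)+\sum_{i=1}^{n-1}w_iw_i^*.
\]
Computing the $a_i$ and $w_i$ changes the right side by a tridiagonal matrix of norm $O(\meps)$. From now on these symbols denote the computed values. For an interval $J$ of indices, let $T_J=\diag(a_i)_{i\in J}+\sum_{i,i+1\in J}w_iw_i^*$, viewed as a matrix of order $|J|$. We have $\magn{w_i}\le3/2$, and $\magn{T_J}\le6$ by row sums.

We diagonalize $T_J$ recursively. For $|J|=1$ this is exact. Otherwise let $m=|J|$ and cut $J$ into intervals $J_1,J_2$ of lengths at most $\lceil m/2\rceil$. Then $T_J=(T_{J_1}\oplus T_{J_2})+ww^*$, where $w$ is one of the $w_i$. Suppose both recursive calls return $(\alpha,\beta)$-diagonalizations with $\alpha,\beta\le1/10$. Their direct sum $(\wt W,\Lambda)$ is an $(\alpha,\beta)$-diagonalization of $T_{J_1}\oplus T_{J_2}$; let $W$ be the associated unitary matrix. Compute
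\[
\zeta=\fl(\wt W^*w),\qquad(\wt V,D)=\alg{UPDATE}(\Lambda,\zeta),\qquad U=\MM(\wt W,\wt V),
\]
and return $(U,D)$.

Since $w$ has at most two nonzero entries, $\magn{\zeta-W^*w}=O(\alpha+\meps)$ and $\magn\zeta\le2$. Also $\magn\Lambda\le7$, so Theorem \ref{thm:update} applies; let $V$ be the unitary matrix it provides. We have $\magn{T_J-W(\Lambda+\zeta\zeta^*)W^*}\le\beta+O(\alpha+\meps)$. So the unitary matrix $WV$ shows that $(U,D)$ is an $(\alpha',\beta')$-diagonalization of $T_J$, where
\[
\alpha'=\alpha+O(m^\nu\meps),\qquad\beta'=\beta+O(\alpha+m\meps).
\]
The lengths decrease geometrically along every branch. Summing the first recurrence gives $\alpha'=O(m^\nu\meps)$, and then the second gives $\beta'=O(m^\nu\meps)$. For small $c$ these bounds maintain the hypothesis $\alpha,\beta\le1/10$.

An interval of length $m$ costs $O(m^\tau+m^2\log\log(1/\meps))$ besides its two recursive calls. These costs sum to the stated bound.
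\end{proof}

The algorithm $\alg{EIG}(A)$ computes $[\wt P,T]=\alg{TRIDIAG}(A)$, obtains a diagonalization $(U,D)$ of $T$ from Lemma \ref{lem:dc}, and returns $(\MM(\wt P,U),D)$.

\begin{theorem}[Main guarantee for \alg{EIG}]\label{thm:eig}
Let $A$ be an $n\times n$ Hermitian matrix and let $n^\nu\ell(n)\meps\le c$. Then $\alg{EIG}(A)$ returns a diagonalization with error $O(n^\nu\ell(n)\meps)$ in $O(n^\tau\ell(n)+n^2\log\log(1/\meps))$ operations. Consequently, for every $\eps\in(0,1/4)$ it achieves (\ref{goal}) deterministically with
\[
\lg(1/\eps)+\nu\lg n+\lg\ell(n)+O(1)
\]
bits of precision and $O(n^\tau\ell(n)+n^2\log\log(1/\eps))$ operations.
\end{theorem}
\begin{proof}
Rounding the lower triangle of the input and mirroring it changes $A$ by at most $\sqrt n\,\meps\magn A$, by (\ref{entrywise}). Add to this the errors in Theorem \ref{thm:trid}, in Lemma \ref{lem:dc} and in the final product. For the last statement, let $\meps$ be the largest power of two below $c\eps/(n^\nu\ell(n))$. Then $\log\log(1/\meps)=O(\ell(n)+\log\log(1/\eps))$.
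\end{proof}

\section{Refinement to optimal precision}\label{sec:refine}
In the basis found by \alg{EIG}, the matrix $A$ is nearly diagonal. We group the diagonal entries into clusters. The coupling between different clusters is removed by first order perturbation theory. The block of one cluster has tiny norm after a shift, so a second call to \alg{EIG} diagonalizes it with negligible absolute error. Ogita and Aishima \cite{OA1,OA2} use this division of labor to refine eigenvectors in higher precision. We stay at the working precision and choose the clusters so that one step suffices for every spectrum.

In this section $\M$ is any routine for multiplying $n\times n$ matrices that takes $O(n^\tau)$ operations and satisfies
\begin{equation}\label{Mbound}
\magn{\M(X,Y)-XY}\le\mu\meps\magn X\magn Y,\qquad\text{where }\sqrt n\le\mu=O(n^\nu).
\end{equation}
It may be $\MM$ itself. We restore orthogonality by one Newton--Schulz step,
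\[
\alg{POLISH}(U)=\tfrac12\,\M\big(U,\,3I-\M(U^*,U)\big).
\]

\begin{lemma}\label{lem:polish}
Let $\mu\meps\le1$, and let $\magn{U-Q}\le\delta\le1/2$ for a unitary $Q$. The unitary polar factor $Q'$ of $U$ satisfies $\magn{Q'-Q}\le2\delta$ and $\magn{\alg{POLISH}(U)-Q'}=O(\delta^2+\mu\meps)$.
\end{lemma}
\begin{proof}
The singular values of $U$ are within $\delta$ of $1$. So $U=Q'(I+E)$ with $E$ Hermitian and $\magn E\le\delta$, which gives the first claim. For the second, $\frac12U(3I-U^*U)=Q'(I-\frac32E^2-\frac12E^3)$, and evaluating the left side commits an error of $O(\mu\meps)$.
\end{proof}

Fix $\delta=Cn^\nu\ell(n)\meps$ so that \alg{EIG} has error $\delta$ on all matrices of order at most $n$. Since $\ell(n)^2=O(\sqrt n)$,
\begin{equation}\label{small}
\meps\le c\,n^{-4\nu-3}\quad\implies\quad n\delta^2\le\meps^{3/2}.
\end{equation}

\begin{algorithm}[H]
\caption{$\alg{REFINE}(A)$}
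\begin{algorithmic}[1]
\State $(U_0,D)\gets\alg{EIG}(A)$, ordered so that $d_1\le\dots\le d_n$
\State $U_1\gets\alg{POLISH}(U_0)$
\State $B\gets\alg{HERM}\big(\M(U_1^*,\M(A,U_1))\big)$
\State $g\gets\delta\sqrt{n/\meps}\cdot\max_i|d_i|$
\State Cut $\{1,\dots,n\}$ into clusters, separating $i$ from $i+1$ whenever $\fl(d_{i+1}-d_i)>g$
\State $\wt X_{ij}\gets b_{ij}/(d_j-d_i)$ if $i,j$ lie in different clusters, and $\wt X_{ij}\gets0$ otherwise
\For{each cluster $J$, with $d_J=\min_{i\in J}d_i$}
\State $H_J\gets B_{J,J}-d_JI$,\quad $(W_J,\Theta_J)\gets\alg{EIG}(H_J)$
\EndFor
\State $U_2\gets\alg{POLISH}\big(\bigoplus_JW_J\big)$,\quad $D'\gets\bigoplus_J(\Theta_J+d_JI)$
\State \Return $\big(\M(\M(U_1,I+\wt X),U_2),\ D'\big)$
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Main guarantee for \alg{REFINE}]\label{thm:refine}
Let $A$ be an $n\times n$ Hermitian matrix and let $\meps\le c\,n^{-4\nu-3}$. Then $\alg{REFINE}(A)$ returns a diagonalization with error $O(\mu\meps)$ in $O(n^\tau\ell(n)+n^2\log\log(1/\meps))$ operations.
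\end{theorem}
\begin{proof}
There are eight calls to $\M$, and the orders of the clusters sum to $n$. So the operation count follows from Theorem \ref{thm:eig}. Rounding the input costs $\sqrt n\,\meps\magn A\le\mu\meps\magn A$, so we may assume that $A$ is stored exactly. The case $A=0$ is trivial, and all estimates are homogeneous, so we take $\magn A=1$. Then $g=\Theta(\delta\sqrt{n/\meps})$, and (\ref{small}) gives
\begin{equation}\label{scales}
\delta^2\le\meps,\qquad\delta=O(g),\qquad\delta ng=O(\sqrt n\,\meps).
\end{equation}
In the matrix identities below, $O(\cdot)$ stands for a matrix of that norm.

\textit{The first basis.} Let $Q_1$ be the polar factor of $U_0$. Lemma \ref{lem:polish} gives $U_1=Q_1+O(\mu\meps)$ and $Q_1^*AQ_1=D+O(\delta)$. Hence
\begin{equation}\label{step1}
B=Q_1^*AQ_1+O(\mu\meps)\qquad\text{and}\qquad B=D+O(\delta).
\end{equation}

\textit{Between clusters.} Let $B_0=\bigoplus_JB_{J,J}$, and let $X$ be given by the formula for $\wt X$ in exact arithmetic. Then $X$ is skew-Hermitian and $DX-XD=B_0-B$. Indices in different clusters have $|d_i-d_j|\ge g/2$, so
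\[
\magn X\le\magn X_F\le2\magn{B-D}_F/g=O(\sqrt n\,\delta/g)=O(\sqrt\meps).
\]
The entries of $\wt X$ have relative error $O(\meps)$, and its diagonal is zero. So $I+\wt X$ is stored exactly and is within $O(\meps)$ of the unitary matrix $\exp(X)$. Moreover,
\begin{equation}\label{step2}
\exp(-X)B\exp(X)=B+(BX-XB)+O(\meps)=B_0+O(\delta\sqrt\meps+\meps)=B_0+O(\meps).
\end{equation}

\textit{Inside clusters.} Neighboring $d_i$ in a cluster differ by at most $2g$. With (\ref{step1}) this gives $\magn{H_J}=O(ng+\delta)=O(ng)$, and hence $\magn{\Theta_J}=O(ng)$. The shift rounds only the diagonal, so $H_J=B_{J,J}-d_JI+O(\meps)$. Let $Q_J$ be the polar factor of $W_J$. By Lemma \ref{lem:polish} it is within $2\delta$ of the unitary matrix that \alg{EIG} guarantees. Therefore (\ref{scales}) gives
\[
H_J=Q_J\Theta_JQ_J^*+O(\delta ng)=Q_J\Theta_JQ_J^*+O(\sqrt n\,\meps).
\]
The polar factor of $\bigoplus_JW_J$ is $Q_2=\bigoplus_JQ_J$, so $U_2=Q_2+O(\mu\meps)$. Each $Q_J$ commutes with the shift $d_JI$, and rounding $D'$ costs $O(\meps)$. Thus
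\begin{equation}\label{step3}
B_0=Q_2D'Q_2^*+O(\sqrt n\,\meps).
\end{equation}

Let $Q=Q_1\exp(X)Q_2$, which is unitary. The returned matrix is $Q+O(\mu\meps)$, and (\ref{step1}), (\ref{step2}) and (\ref{step3}) combine to give $A=QD'Q^*+O(\mu\meps)$.
\end{proof}

It remains to supply a routine $\M$ with $\mu=O(\sqrt n)$. Following \cite{OOOR}, we split off the leading bits of each factor so that their product can be found exactly. Since $\MM$ is a black box, we recover that product by rounding its output.

\begin{lemma}[Accurate products]\label{lem:split}
If $\meps\le c\,n^{-3\nu-3}$, then (\ref{Mbound}) can be achieved with $\mu=O(\sqrt n)$, using three calls to $\MM$ and $O(n^2)$ further operations.
\end{lemma}
\begin{proof}
Assume $X,Y\ne0$. Let $L$ be the power of two with $n^{\nu+1/2}\le L<2n^{\nu+1/2}$. Divide each factor by the largest modulus of its entries and multiply it by $L$; undo this scaling on the result. By (\ref{entrywise}) these steps have relative error $O(\sqrt n\,\meps)$. So we may assume that $\magn X$ and $\magn Y$ lie in $[L/2,2nL]$.

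Let $X_1=\alg{round}(X)$, rounding real and imaginary parts, and let $X_2=\fl(X-X_1)$. Then
\[
\magn{X_2}\le n,\qquad\magn{X-X_1-X_2}\le n\meps,\qquad\magn{X_1}\le3\magn X.
\]
Split $Y$ in the same way. We evaluate the identity $XY=X_1Y_1+X_1(Y-Y_1)+(X-X_1)Y$ as
\[
\M(X,Y)=\alg{round}\big(\MM(X_1,Y_1)\big)+\MM(X_1,Y_2)+\MM(X_2,Y).
\]
The entries of $X_1Y_1$ are Gaussian integers of modulus $O(n^2L^2)\le1/(2\meps)$. The error of the first call has norm $O(n^\nu\meps\cdot n^2L^2)=O(n^{3\nu+3}\meps)<1/2$. So the first term is exactly $X_1Y_1$. The other two terms have error
\[
O(n^\nu\meps)\cdot n(\magn X+\magn Y)=O(n^{\nu+1}\meps/L)\magn X\magn Y=O(\sqrt n\,\meps)\magn X\magn Y.
\]
All three terms have norm $O(\magn X\magn Y)$, so by (\ref{entrywise}) the two additions obey the same bound.
\end{proof}

\begin{theorem}[Main guarantee]\label{thm:main}
Let $A$ be an $n\times n$ Hermitian matrix and let $\eps\in(0,1/4)$. With the multiplication routine of Lemma \ref{lem:split}, $\alg{REFINE}(A)$ achieves (\ref{goal}) deterministically using
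\[
\max\big(\lg(1/\eps)+\tfrac12\lg n,\ (4\nu+3)\lg n\big)+O(1)
\]
bits of precision and
\[
O\big(n^\tau\ell(n)+n^2\log\log(1/\eps)\big)
\]
floating point operations. For $\eps\le n^{-4\nu-5/2}$, the number of bits is optimal up to an additive constant.
\end{theorem}
\begin{proof}
Let $\meps$ be the largest power of two below $c\min(\eps/\sqrt n,\,n^{-4\nu-3})$. Lemma \ref{lem:split} and Theorem \ref{thm:refine} give error $O(\sqrt n\,\meps)\le\eps/4$. The operation count follows from $\log\log(1/\meps)=O(\ell(n)+\log\log(1/\eps))$. When $\eps\le n^{-4\nu-5/2}$, the first term of the maximum is the larger one, and it matches Proposition \ref{prop:lower}.
\end{proof}

For larger $\eps$, Theorem \ref{thm:eig} asks for only $O(\log n)$ bits, and these are cheap to simulate. Here we use the trade-off of Remark \ref{rem:words}. We assume a binary format, as in Proposition \ref{prop:lower}, whose exponents and individual digits can be manipulated at unit cost.

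\begin{corollary}[All tolerances]\label{cor:all}
Fix $\eta>0$ and allow arithmetic to be simulated in software. For all $n$ and all $\eps\in(0,1/4)$, one can achieve (\ref{goal}) deterministically in $O(n^{\omega+\eta}+n^2\log\log(1/\eps))$ operations on a machine with $\lg(1/\eps)+\frac12\lg n+O(1)$ bits of precision, with input and output in the machine's own format.
\end{corollary}
\begin{proof}
Choose subroutines with $\tau=\omega+\eta/2$. If $\eps\le n^{-4\nu-5/2}$, apply Theorem \ref{thm:main}. Otherwise $n\ge2$, and by Theorem \ref{thm:eig} some $p=O(\log n)$ bits let \alg{EIG} reach error $\eps/16$ on the stored input. Simulate this run digit by digit with schoolbook arithmetic, at a cost of $O(p^2)$ per operation. The total is $O(n^\tau\ell(n)\log^2n)=O(n^{\omega+\eta})$. By (\ref{entrywise}), rounding the input and the output to the machine's format adds $O(\sqrt n\,\meps)\le\eps/8$ to the error.
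\end{proof}

\begin{remark}[Large tolerances without simulation]
For $\eps>n^{-4\nu-5/2}$ we have not matched the lower bound using only black box calls at the working precision. In that setting our bound is the better of Theorems \ref{thm:eig} and \ref{thm:main}. The exponent $4\nu+3$ has not been optimized. Some threshold of this kind is unavoidable for methods that rely on the subroutines at order $n$, since their error bounds say nothing with fewer than about $\nu\lg n$ bits.
\end{remark}

\end{document}
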